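\documentclass[12pt]{amsart}
\usepackage{amssymb,mathrsfs,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\C}{\mathscr C}
\newcommand{\D}{\mathscr D}
\newcommand{\OO}{\mathscr O}
\newcommand{\g}{\mathfrak g}
\newcommand{\s}{\mathfrak s}
\newcommand{\z}{\mathfrak z}
\newcommand{\one}{\mathbf 1}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Del}{\underline{\mathrm{Rep}}}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{Gaussian laws and integral cumulants in semisimple tensor categories}
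\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify connected semisimple tensor categories in characteristic zero, with no assumption on growth, and deduce that all their objects have spectral measures built from gaussian variables. We also prove a Chevalley theorem for invariants in an arbitrary semisimple tensor category, which explains why moments count set partitions.
\end{abstract}

\maketitle

\section{Introduction}

The Sato--Tate measure of a compact linear group is the law of the trace of a Haar-random element. It depends only on the category of representations, since its moments count invariants in tensor products. Forey, Fres\'an and Kowalski~\cite{FFK} turned this fact into a definition. Let $\C$ be a semisimple tensor category, and put $i(M)=\dim\Hom(\one,M)$. A positive measure $\mu$ on $\mathbb C$ is a \emph{spectral measure} of an object $M$ if
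\[
\int_{\mathbb C}z^a\bar z^b\,d\mu(z)=i(M^{\otimes a}\otimes (M^*)^{\otimes b})
\]
for all integers $a,b\geq0$. They prove existence when $M$ is self-dual or satisfies Carleman's condition, and they ask whether the measures can be chosen compatibly for all objects.

\begin{example}
The standard objects of Deligne's categories $\Del(GL_t)$, $\Del(O_t)$ and $\Del(S_t)$ have the complex gaussian, the real gaussian and the Poisson law as spectral measures~\cite{FFK}.
\end{example}

Which laws can occur? By Deligne's theorem~\cite{D02}, categories of moderate growth come from supergroups. Beyond this range, growth can be enormous~\cite{Sn}. Harman and Snowden~\cite{HS} suggest that tensor categories should nevertheless resemble algebraic groups, and they describe the analogues of finite groups. We begin with the analogues of connected groups.

\begin{definition}[Connected category]
A Lie algebra $\g$ in $\C$ is \emph{natural} if it is given an action on every object, compatible with tensor products and with all morphisms, which is the adjoint action on $\g$ itself. We call $\C$ \emph{connected} if some natural Lie algebra acts non-trivially on every simple object other than $\one$.
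\end{definition}

If $\C$ is finitely generated, then the Lie algebra of its fundamental group~\cite[\S\,8]{D90} is natural. The category of representations of a reductive group is connected exactly when the group is. The categories $\Del(GL_t)$ and $\Del(O_t)$ are connected, and $\Del(S_t)$ is not. Our first main result says that there are no further connected examples.

\begin{theorem}\label{th-conn}
Let $\C$ be a finitely generated connected semisimple tensor category over an algebraically closed field $k$ of characteristic zero. After an extension of scalars, $\C$ is equivalent to a full tensor subcategory of
\[
\Rep(G)\boxtimes\D_1\boxtimes\cdots\boxtimes\D_r,
\]
where $G$ is a linearly reductive supergroup and each $\D_j$ is $\Del(GL_{t_j})$ or $\Del(O_{t_j})$ for some $t_j\in k\setminus\Z$.
\end{theorem}

This answers the questions of existence and compatibility for connected categories.

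\begin{corollary}\label{cor-gauss}
For $\C$ as above, there are random variables $\chi_M$ on one probability space with
\[
\chi_{M\oplus N}=\chi_M+\chi_N,\quad \chi_{M\otimes N}=\chi_M\chi_N,\quad \chi_{M^*}=\overline{\chi_M},\quad \mathbb E(\chi_M)=i(M).
\]
Each $\chi_M$ is a polynomial in independent gaussian variables, whose coefficients are bounded random variables independent of them. Its law is a spectral measure of $M$.
\end{corollary}

\begin{proof}
It suffices to treat each factor in Theorem~\ref{th-conn}. The objects of $\Rep(G)$ act by bounded commuting normal operators on the Hilbert space with the simple objects as orthonormal basis, so the spectral theorem applies. The fusion rules of $\D_j$ are the stable ones of the unitary or orthogonal groups~\cite[\S\S\,9--10]{D07}. The stable characters are polynomials in the traces $\Tr(g^m)$ and their conjugates, whose limiting moments are those of independent gaussians~\cite{DS}.
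\end{proof}

Our second main result needs no connectedness. We write $\Phi(M)$ for the largest subobject of $M$ of moderate growth.

\begin{theorem}\label{th-free}
Let $\C$ be a semisimple tensor category over $k$, and let $X$ be an object. Then the algebra $A=\Phi(\Sym X)$ is a symmetric algebra, and $\Sym X$ is a free $A$-module.

If the only objects of moderate growth are the sums of copies of $\one$, then there are integers $\gamma(M_1,\ldots,M_n)\geq0$ such that
\begin{equation}\label{eq-cum}
i(M_1\otimes\cdots\otimes M_n)=\sum_{\pi}\prod_{B\in\pi}\gamma((M_j)_{j\in B}),
\end{equation}
where $\pi$ runs over the partitions of $\{1,\ldots,n\}$.
\end{theorem}

In other words, the invariants of such a category have a basis of partition diagrams with labelled blocks, and \emph{the cumulants of its spectral measures are non-negative integers}. The Poisson law corresponds to one label for blocks of each size, and the real gaussian to one label for pairs only. Here is a consequence for ordinary groups, which covers fixed-point statistics.

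\begin{corollary}
Let $(G_n)$ be compact groups such that the least dimension of a non-trivial irreducible representation of $G_n$ tends to infinity. Let $\chi_n$ be a character of $G_n$. If all mixed moments of $\chi_n$ and $\overline{\chi_n}$ converge, then the limiting cumulants are non-negative integers.
\end{corollary}

\begin{proof}
The corresponding representations generate a semisimple tensor category in the ultraproduct of the categories $\Rep(G_n)$. An object killed by a Schur functor has bounded dimension, so it is trivial. Now apply~\eqref{eq-cum}.
\end{proof}

Theorem~\ref{th-free} is modelled on theorems of Chevalley and Kostant; see~\cite{Et} for the adjoint object of Deligne's categories. Its proof uses the big polynomial rings of Erman, Sam and Snowden~\cite{ESS}. The study of Lie algebras in general tensor categories goes back to Deligne~\cite{D96} and Vogel~\cite{Vo}, and Section~\ref{sec-cas} is in the spirit of Vogel's calculus. The main difficulty in Theorem~\ref{th-conn} is that no roots or Cartan subalgebras are available at the outset. We produce a long root element by combining Kostrikin's descent on nilpotent elements~\cite{Ko} with an idea from the theory of the Wallach set~\cite{FK}. We then use the structure theory of finitary Lie algebras~\cite{Ba,DFGG}, and an argument familiar from root-graded Lie algebras~\cite{BM}.

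\subsection*{Conventions}
The field $k$ is algebraically closed of characteristic zero. Tensor categories are symmetric, rigid and abelian, with finite-dimensional Hom spaces and $\End(\one)=k$. We denote by $\C$ a semisimple one, so simple objects have non-zero dimension. An object has \emph{moderate growth} if the lengths of its tensor powers grow at most exponentially or, equivalently, if a Schur functor kills it~\cite{D02}. Formulas with elements abbreviate identities between morphisms, with the usual sign rule. We call the factors of a tensor its \emph{legs}.

\section{Sections over a large algebra}

We work in $\C\boxtimes\mathrm{sVec}$, so that an odd line $\bar\one$ is available. The following construction is standard; compare~\cite[\S\,2]{D02} and~\cite{BSY}.

\begin{lemma}
There is a simple commutative ind-algebra $R$ such that every non-zero countably presented commutative $R$-algebra $A$ has a \emph{point}, that is, a morphism of $R$-algebras $A\to R$.
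\end{lemma}

\begin{proof}
Build a chain $(R_\alpha)_{\alpha<\omega_1}$ from $R_0=\one$, taking unions at limit ordinals. To get $R_{\alpha+1}$, well-order the countably presented $R_\alpha$-algebras, tensor successively with each one which does not give zero, and divide by a maximal ideal. The union $R$ is simple. Any $A$ as in the statement is defined over some $R_\alpha$, and was used at that step.
\end{proof}

A \emph{module} will mean a direct summand $E$ of some $M_R=M\otimes R$. Its \emph{sections} form the super vector space $\omega(E)=\Hom(\one,E)\oplus\Hom(\bar\one,E)$. We write $\omega(M)=\omega(M_R)$. This is an exact functor of $M$, by semisimplicity, and $K=\omega(R)$ is a purely even algebraically closed field.

\begin{lemma}\label{lm-null}
Let $A$ be a countably presented $R$-algebra and $E$ a module. If an $R$-linear map $E\to A$ vanishes at every point of $A$, then $\Sym^nE\to A$ is zero for large $n$.
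\end{lemma}

\begin{proof}
The map is a section $\theta$ of $A\otimes_R\Sym(E^*)$. The quotient by $\theta-1$ has no point, so it is zero. Since $\theta$ is homogeneous of degree $1$, it is nilpotent. Finally, $\theta^n$ is the map in question.
\end{proof}

\begin{lemma}\label{lm-rank}
Let $f\colon E\to F$ be a morphism of modules.
\begin{enumerate}
\item Finitely many linearly independent homogeneous sections span a free direct summand.
\item If $f$ kills all sections, then $f=0$.
\item If $f$ has finite rank on the sections of one parity, then $f$ factors through a free module of finite rank.
\item An object $M$ has moderate growth if and only if $\omega(M)$ is finite-dimensional.
\end{enumerate}
\end{lemma}

\begin{proof}
A non-zero section $v$ of $E$ defines a map $E^*\to R$, which is onto because $R$ is simple. By semisimplicity, some section of $E^*$ takes the value $1$ on $v$. This gives (1) by induction.

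If $f$ kills the even sections, then Lemma~\ref{lm-null} with $A=\Sym(E^*)$ gives $\Sym^nf=0$ for some $n$. If it kills the odd ones, then likewise $\Lambda^nf=0$. If both hold, then $f^{\otimes n^2}=0$, since a partition of $n^2$ has a row or column of length at least $n$. By (1), applied to $E^*\otimes F$, we get $f=0$.

For (3), divide $F$ by a free summand of finite rank so that $f$ kills, say, the even sections. Then $\Sym^nf=0$, so the rank on odd sections is less than $n$, and we conclude by (2). Finally, (4) follows from (1), (2) and the criterion by Schur functors.
\end{proof}

In particular, tensors can be tested by pairing each leg with sections.

\section{Proof of Theorem~\ref{th-free}}

Put $B=\Sym X$. The following is the super version of a theorem of~\cite{ESS}, with the same proof.

\begin{lemma}
The graded supercommutative $K$-algebra $\omega(B)$ is free.
\end{lemma}

\begin{proof}
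Sections of $X^*_R$ define derivations of degree $-1$. By Euler's formula and Lemma~\ref{lm-rank}, no non-zero homogeneous element of positive degree is killed by all of them.

Choose minimal homogeneous generators, and suppose that they are not free. Then there are a generator $f$ of some degree $d$, a free subalgebra $A'$ generated by all generators of smaller degree and some others of degree $d$, and a homogeneous relation $\sum_{j\leq n}a_jf^j=0$ with $a_j\in A'$ and $a_n\neq0$. Here $n=1$ if $f$ is odd. Choose $n$ minimal, and then $\deg a_n$ minimal. Our derivations map $A'$ and $f$ into $A'$. Applying them to the relation shows first that $a_n$ is a scalar, and then that they all kill $na_nf+a_{n-1}$. This element is therefore zero, which contradicts the minimality of the generators.
\end{proof}

Let $F\subset A_+$ be a graded subobject of finite length, and let $Z$ be the kernel of $F\otimes B\to B$. The module $F_R$ is free of finite rank, so $\omega(Z)$ is the module of syzygies between finitely many elements of $\omega(B)$. These lie in a noetherian subalgebra over which $\omega(B)$ is free, so $\omega(Z)$ is finitely generated. Hence $\omega(Z/B_+Z)$ is finite-dimensional, and $Z/B_+Z$ has moderate growth.

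By semisimplicity, $Z$ is generated by $\Phi(Z)$, which is the kernel of $F\otimes A\to A$. This says that $\mathrm{Tor}_1^A(A/A_+,B)=0$. Thus $B=A\otimes H$, where $H$ is a graded complement of $A_+B$.

Now let $P$ be a graded complement of $A_+^2$ in $A_+$. Differentiation gives a map of free graded $A$-modules
\[
A\otimes P\longrightarrow\Phi(B\otimes X)=A\otimes\Phi(H\otimes X),\qquad a\otimes p\longmapsto a\,dp .
\]
Multiplication sends $dp$ to $\deg(p)p$ and sends $A_+\Phi(B\otimes X)$ into $A_+^2$. So the map is injective modulo $A_+$, and hence injective. If the surjection $\Sym P\to A$ had a kernel, the differential of its part of lowest degree would be a non-zero subobject of $A\otimes P$ killed by this map. Therefore $A=\Sym P$.

To get~\eqref{eq-cum}, take $X=M_1\oplus\cdots\oplus M_n$, choose $P$ multigraded, and extract the multilinear part. The number $\gamma(M_1,\ldots,M_n)$ is the dimension of the multilinear part of $A_+/A_+^2$.\qed

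\section{The Casimir operator}\label{sec-cas}

In this section and the next, $\g$ is a non-abelian natural Lie algebra which is a simple object, and whose invariants in $\g\otimes\g^*$ are reduced to $\one$. We write $\beta$ for the bracket, and often $x$ for $\ad x$.

\begin{lemma}
The Killing form $\kappa$ of $\g$ is non-degenerate.
\end{lemma}

\begin{proof}
The bracket is onto, so it has a section $y\mapsto y'\otimes y''$ with values in $\Lambda^2\g$. This section is equivariant. Evaluating it on $[z,y]=-[y,z]$ gives
\[
[z,y']\otimes y''+y'\otimes[z,y'']=-[y,z']\otimes z''-z'\otimes[y,z''].
\]
Apply $\ad x$ to the first leg, and take the trace between $z$ and that leg. For an operator $A$, let $b(A)$ be this partial trace of $z\mapsto Az'\otimes z''$. The endomorphism $x\mapsto b(\ad x)$ has trace $-\dim\g\neq0$, so it equals $-1$. The Jacobi identity gives $[[x,y'],y'']=\frac12[x,y]$. We obtain
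\[
-\kappa(x,y')y''+\tfrac12[x,y]=-b(\ad x\ad y)+[y,x].
\]
Antisymmetrizing yields $\kappa(x,y')y''-\kappa(y,x')x''=2[x,y]$. So $\kappa\neq0$, and $\g$ is simple.
\end{proof}

We write $\sum_ee\otimes e$ for the inverse of $\kappa$. The Casimir operator $C=\sum e^2$ is a scalar on each simple object, and equals $1$ on $\g$. Let $\Omega=\sum e\otimes e$ act on $\g\otimes\g$. On $\g^{\otimes n}$ we have $C=n+2\sum_{i<j}\Omega_{ij}$, and each $\Omega_{ij}$ is diagonalizable.

Using $\kappa$, we view the elements of $\g\otimes\g$ as operators on $\g$. Let $\delta=\ad\colon\g\to\g\otimes\g$, and let $s$ be the flip. Then $\beta\delta=1$ and
\begin{equation}\label{eq-om}
\Omega(x\otimes y)=-xy,\qquad \Omega(1-s)=-\delta\beta .
\end{equation}
Hence $\g\otimes\g=S\oplus\delta(\g)\oplus X$, where $S=\Sym^2\g$, and $\Omega$ is $-\frac12$ on $\delta(\g)$ and $0$ on $X$. In particular, an invariant $3$-tensor which is skew in two legs is a multiple of the bracket.

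Put $\Delta_a=a\otimes1+1\otimes a$ and $D_a=a\otimes1-1\otimes a$. On operators, $D_a$ is the anticommutator with $\ad a$. It exchanges $S$ and $\Lambda^2\g$, and
\begin{equation}\label{eq-D}
[D_a,D_b]=\Delta_{[a,b]},\qquad \sum D_e^2=2-2\Omega,\qquad \beta D_ay=-2(\Omega y)(a)\quad(y\in S).
\end{equation}

\begin{proposition}\label{pr-inv}
The operator $\Omega$ is invertible on $S$.
\end{proposition}

\begin{proof}
Let $N$ be the kernel of $\Omega$ in $S$ and $\Pi$ the spectral projector onto it. Let $X_N$ be the span of the $D_aN$, which lies in $X$ by~\eqref{eq-D}. By~\eqref{eq-om}, $X$ is orthogonal to the products of at most two operators $\ad a$, and $N$ to the products of at most three. So the formulas
\[
\psi(w)=\langle w,a_1a_2a_3\rangle,\qquad q(n)=\langle n,a_1a_2a_3a_4\rangle
\]
define morphisms $\psi\colon X\to\Sym^3\g$ and $q\colon N\to\Sym^4\g$. Up to non-zero constants,
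\[
\psi(w)=\sum\Omega D_ew\otimes e,\qquad q(n)=\sum\psi(D_en)\otimes e .
\]
The main point is to prove that $q=0$.

Consider the part of $S\otimes\g$ where $C=2$, that is, where $\Omega_{12}+\Omega_{13}+\Omega_{23}=-\frac12$. Put $\pi=\frac12(1+s_{12})$, $u=\Omega_{12}$, $p=\pi s_{23}$ and $\chi=\pi\delta_{23}\beta_{23}$. Multiply the relation just stated by $\pi$ on the left and $s_{23}$ on the right. Using~\eqref{eq-om}, we get
\begin{equation}\label{eq-rel}
up+pu+\tfrac12p+\chi=\tfrac12\bigl(u+\tfrac12\bigr).
\end{equation}

\emph{Step 1: eigenvalues come in pairs.} Let $q'\colon N\to\Sym^4\g$ be any morphism with $C=2$ on its first three legs, for instance $q$. Comparing the four triples of legs gives $\Omega_{13}q'=\Omega_{24}q'$. Hence
\[
w=\beta_{12}\Omega_{13}q'=-\beta_{12}\Omega_{14}q'.
\]
Now $\beta_{12}\Omega_{13}(x^{\otimes3})=(\ad x)^3$ is skew. So $w$ is skew in its first leg and either of the other two, and is therefore totally skew. Its first two legs have $C=2$, so they lie in $X$. Thus all $\Omega_{ij}$ kill $w$, and $C=3$ on $w$. As $C=2$ on $N$, we get $w=0$.

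It follows that $\chi q'=\chi uq'=0$. Applying~\eqref{eq-rel} to $q'$ and then to $uq'$ gives
\[
puq'=-\tfrac12\bigl(u+\tfrac12\bigr)q',\qquad p\,u\bigl(u+\tfrac12\bigr)q'=u\bigl(u+\tfrac12\bigr)q'.
\]
So $u(u+\frac12)q'$ is again totally symmetric, and is a morphism of the same kind.

Let $X_0\subset X_N$ be simple. Each component $F$ of $\psi|_{X_0}$ in an eigenspace of $u(u+\frac12)$ thus satisfies $pF=F$ and $puF=-\frac12(u+\frac12)F$. It can be an eigenvector of $u$ only for the eigenvalue $-\frac16$. We conclude:
\begin{itemize}
\item[$(*)$] if an eigenvalue $\alpha\neq-\frac16$ of $u$ occurs in $\psi|_{X_0}$, then so does $\alpha'=-\frac12-\alpha$, and $\alpha'\neq\alpha$.
\end{itemize}
Since $\psi$ has values in the image of $u$, neither $0$ nor $-\frac12$ occurs.

\emph{Step 2: $X_0$ is self-dual and occurs once in $X$.} Let $f\in\End(X)$ be skew-adjoint, viewed as an invariant tensor with inputs $1,2$ and outputs $3,4$. On invariants, $\Omega_{13}=\Omega_{24}$ and $\Omega_{12}+\Omega_{13}+\Omega_{14}=-1$. So $f=-(\Omega_{13}+\Omega_{14})f$. Moreover, $f$ is the sum of a tensor which is skew in $1,3$ and symmetric in $2,4$, and of one with the opposite symmetries. By~\eqref{eq-om}, $f$ is therefore a sum of maps $x\otimes y\mapsto d(x,[y,\cdot])$, up to flips of inputs or outputs. Here $d\colon S\to\g$ is a morphism, necessarily totally symmetric as a $3$-tensor.

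Such a $d$ kills every eigenspace of $\Omega$ other than that of $-\frac12$. By Step 1, it kills $N$ and all $D_aD_bN$. Write a general element of $N$ symbolically as $c\otimes c$. Equivariance of $d$ gives
\[
d(c,[c,v])=0,\qquad d(c,[[c,a],v])=d([a,c],[c,v])=0 .
\]
Hence $f$ kills $X_N$.

If $\phi\in\End(X)$ is any projector onto $X_0$, it follows that $\phi^*$ is the identity on $X_0$. So $X_0$ is self-dual and $\ker\phi=X_0^\perp$. Since $X_0$ has only one complement, it has multiplicity one.

\emph{Step 3: only $-\frac16$ occurs.} Suppose that $\alpha,\alpha'$ are as in $(*)$, and let $\Pi_\alpha,\Pi_{\alpha'}$ be the spectral projectors of $u$. Then~\eqref{eq-rel} gives $\Pi_\alpha\chi\Pi_{\alpha'}=0$.

On the other hand, $\chi=\pm\iota\iota^*$ with $\iota=\pi(1\otimes\delta)$. The part of $\g\otimes\g$ where $C=2$ is $X\oplus N$. We have $\iota w=\frac12\sum D_ew\otimes e$ for $w\in X$, and $\iota N\subset N\otimes\g$. By Step 2, the operator $\Pi_\alpha\chi\Pi_{\alpha'}$ equals
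\[
\pm(\Pi_\alpha\iota|_{X_0})(\Pi_{\alpha'}\iota|_{X_0})^*
\]
on the $X_0$-isotypic part. This is a surjection onto $X_0$ followed by an injection, so it is not zero. This is a contradiction.

\emph{Step 4: $q=0$.} Let $Y$ be the span of the $\Omega D_aD_bN$. By Step 3, $\Omega$ acts on $Y$ as $\mu=-\frac16$. Put $M=\sum D_e\Pi D_e$. We claim that
\begin{equation}\label{eq-three}
D_aY\subset X_N\oplus\delta(\g),\qquad M|_{X_N}=2,\qquad \sum D_eMD_e=4\Pi .
\end{equation}

For the first claim, let $n\in N$. Modulo $X_N$, we have $D_a\Omega D_bD_cn\equiv\mu D_aD_bD_cn$, which is symmetric in $a,b,c$. So it suffices to take $a=b=c$. Let $\hat\theta$ denote the action on $\g\otimes\g$ of $\theta\in\g\otimes\g$. Then $(\ad D_a)^3\Omega=8\hat\theta$ with $\theta=(\ad a)^3$. As $\theta$ is skew, $\hat\theta$ is a combination of operators $D_e\Delta_{e'}$ and $D_e$, so it maps $N$ into $X_N$. Expanding gives $3D_a\Omega D_a^2n-\Omega D_a^3n\in X_N$, and the second term lies in $\delta(\g)$.

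For the second claim, let $w\in X_N$. Then
\[
2w=\sum D_e^2w=Mw+\mu^{-1}\sum D_e\Omega D_ew.
\]
The last sum is a multiple of $\iota^*\psi(w)$, which vanishes because $\psi(w)$ is symmetric.

For the third claim, view $\Pi$ as an invariant $4$-tensor. Its images under permutations of the legs are $\Pi_2=\Pi$, $\Pi_3$ and $\Pi_4$, where $\Pi_j$ is symmetric in the legs $1,j$ and $\Omega_{1j}\Pi_j=0$. The tensor $\beta_{12}(\Pi_3-\Pi_4)$ is a multiple of the bracket, with coefficient proportional to $\Tr(\Omega\Pi)=0$. So $\Omega_{12}\Pi_3=\Omega_{12}\Pi_4$. Call this tensor $\Theta_2$, and define $\Theta_3,\Theta_4$ likewise. Then $\Theta_j+\Theta_l=-\Pi_m$ whenever $\{j,l,m\}=\{2,3,4\}$. The operation $\theta\mapsto\sum D_e\theta D_e$ is $2(\Omega_{14}-\Omega_{13})$. Hence $M=2(\Theta_4-\Theta_3)=2(\Pi_4-\Pi_3)$, and $\sum D_eMD_e=-4(\Theta_3+\Theta_4)=4\Pi$.

Now let $y\in Y$. By~\eqref{eq-D} and~\eqref{eq-three}, we have $D_ay=w_a-2\mu\,\delta(y(a))$ with $w_a\in X_N$. Since $M$ kills $\delta(\g)$, we get $\sum D_ew_e=\frac12\sum D_eMD_ey=2\Pi y=0$. Also $\sum D_e\delta(y(e))=-2\Omega y$. So $(2-2\mu)y=4\mu^2y$, and $y=0$.

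\emph{Step 5.} We now know that $N\oplus X_N$ is stable under the action of $\g$ on either leg. The orthogonal projector onto it is $\Pi+\frac12M$. This projector commutes with $\g\oplus\g$, so it is a scalar by our assumption on $\g$. It kills $\delta(\g)$, so it is zero.
\end{proof}

\section{Extremal elements}

We now assume in addition that $\g$ does not have moderate growth. Then $L=\omega(\g)=L_0\oplus L_1$ is an infinite-dimensional Lie superalgebra over $K$, on which $\kappa$ is non-degenerate.

\begin{lemma}\label{lm-nd}
Let $x\in L$ be non-zero and homogeneous.
\begin{enumerate}
\item The operator $\ad x$ has infinite rank on $L_0$ and on $L_1$.
\item If $x$ is even, then $x^2L_0\neq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
If (1) fails, then $\ad x$ has finite rank by Lemma~\ref{lm-rank}. The spaces $F_1=Kx+[x,L]$ and $F_{j+1}=F_j+[F_j,L]$ are then finite-dimensional. By~\eqref{eq-om}, $\Omega$ maps $x\otimes L+L\otimes x$ into $F_2\otimes F_2$, and $F_j\otimes F_j$ into $F_{j+1}\otimes F_{j+1}$. By Proposition~\ref{pr-inv}, the identity of $S$ is a polynomial in $\Omega$ without constant term. So the symmetric product of $x$ with any $v\in L$ lies in $F_d\otimes F_d$ for a fixed $d$. Then $L=F_d$, which is absurd.

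Suppose that $x$ is even and $x^2L_0=0$. Then $x^2$ has finite rank. Let $\eta,\eta'\in L_1$ with $x^2\eta'=0$. We have $x^2[L_1,L_1]=0$, and $\sigma^3$ lies in the ideal $((\sigma+\tau)^2,\tau^2)$ of $K[\sigma,\tau]$. So the Leibniz rule gives $[x^3\eta,\eta']=0$. By (1), we get $x^3\eta=0$, and hence $x^3=0$.

Put $I=x^2L$, a finite-dimensional odd subspace. Then $\Omega(x\otimes x)=-x^2$ lies in $I\otimes I$. This space is the image of $\Delta_x^4=6\,x^2\otimes x^2$, so it is stable under $\Omega$. Proposition~\ref{pr-inv} gives $x\otimes x\in I\otimes I$, which is impossible since $x$ is even.
\end{proof}

\begin{proposition}\label{pr-ext}
There is a non-zero $e\in L_0$ such that $\ad e$ is nilpotent on $\g_R$ and $[e,[e,L_0]]=Ke$.
\end{proposition}

Call a morphism $\g^{\otimes n}\to\g^{\otimes m}$ \emph{shortening} if $m<n$. The common kernel $T_n$ of these morphisms is the sum of the simple subobjects of $\g^{\otimes n}$ which occur in no lower power. It is non-zero for every $n$, as otherwise $\g$ would have moderate growth. A graded subspace $I\subset L$ is \emph{extreme} if $I^{\otimes n}\subset\omega(T_n)$ for all $n$. An element is extreme if its span is. We distinguish two cases.

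\subsection{There is a non-zero even extreme element}
Let $\OO_n$ be the quotient of $\Sym^n\g$ by the simple subobjects which occur in lower tensor powers. Then $\OO=\bigoplus\OO_n$ is an algebra, in which we view $a\in\g$ as the function $x\mapsto\kappa(a,x)$. Its points are the even extreme elements, so $\OO_n\neq0$ for all $n$. The identity $(\ad x)^3=0$ holds in $\OO$, since it comes from a shortening morphism.

Let $m_a$ be multiplication by $a$, and let $H$ act on $\OO_n$ as $\frac12(C-n)$. Then $v_a=[H,m_a]$ is the derivation given by the vector field $x\mapsto-x^2a$. The bracket of $v_a$ and $v_b$ is a multiple of
\[
[x^2a,xb]+[xa,x^2b]=\tfrac13x^3[a,b]=0,
\]
and $v_a(b)=v_b(a)$. So for each $z\in k$, the operators $zm_a+v_a$ commute. The formula
\[
\Psi_z(a_1\cdots a_n)=(zm_{a_1}+v_{a_1})\cdots(zm_{a_n}+v_{a_n})1
\]
defines a morphism $\Sym^n\g\to\OO_n$. It factors through $\OO_n$, by the definition of that object. We have $\Psi_zH=H\Psi_z$ and $\Psi_zm_a=(z+\ad H)(m_a)\Psi_z$. Hence the $\Psi_z$ commute with each other, and their kernels are ideals.

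Replace $\OO$ by a graded quotient to which all $\Psi_z$ descend, which is non-zero in every degree, and for which the length of $\OO_2$ is minimal. On $\OO_2$ we have $\Psi_z=z(z+\Omega)$. By Proposition~\ref{pr-inv}, we can choose $z\neq0$ such that $\Psi_z$ has a kernel in degree $2$. By minimality, $\Psi_z$ vanishes in large degree.

By Lemma~\ref{lm-null}, $\OO$ has a non-zero point $x$. Then
\[
f(a)=\sum_n\frac1{n!}\Psi_z(a^n)(x)=1+z\kappa(a,x)+\cdots
\]
is a non-constant \emph{polynomial} on $L_0$. Let $x(a)$ be the formal flow of the commuting fields $v_a$, starting from $x$. It satisfies $\partial_bx(a)=-x(a)^2b$ and $(\ad x(a))^3=0$. The gradient $G$ of $f$ equals $zf(a)x(a)$. We deduce the polynomial identities
\begin{equation}\label{eq-pde}
z(f\,\partial_bG-\partial_bf\cdot G)=-[G,[G,b]],\qquad (\ad G)^3=0 .
\end{equation}

Choose a zero $a_0$ of $f$ at which the order of vanishing $m$ is minimal. On any finite-dimensional affine subspace through $a_0$ on which the order is still $m$, exactly one irreducible factor of $f$ vanishes at $a_0$, and it does so to order one. So the leading term of $f$ at $a_0$ is the $m$-th power of a linear form. This form is $\kappa(e,\cdot)$, where $e\in L_0$ is a leading coefficient of $G$. Comparing leading terms in~\eqref{eq-pde} gives
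\[
[e,[e,b]]=\frac zm\kappa(e,b)e\quad(b\in L_0),\qquad(\ad e)^3=0.
\]
This proves the proposition in the first case.

\subsection{There is no non-zero even extreme element}
By Lemma~\ref{lm-null}, $\OO_n=0$ for some $n$. So extreme subspaces are odd and have dimension less than $n$. Let $I$ be a maximal one. Call $F\in\omega(\g^{\otimes n})$ \emph{compatible} if $F\otimes I^{\otimes j}\subset\omega(T_{n+j})$ for all $j$.

There is an integer $m$ such that every compatible tensor vanishes when $m$ of its legs are paired with elements of $I^\perp$. Indeed, the compatibility conditions form an ideal of the tensor algebra of $\g_R$, stable under permutations. The even and odd points of the quotient lie in $I$, by maximality. By Lemma~\ref{lm-null}, the ideal contains $\Sym^a(I^\perp)$ and $\Lambda^a(I^\perp)$ for some $a$. So it contains $(I^\perp)^{\otimes a^2}$, as required. In particular $I\neq0$, since $T_m\neq0$.

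Take a non-zero $\xi\in I$. Then $[\xi,\xi]=0$. By Lemma~\ref{lm-nd}, there is an odd $\eta\in I^\perp$ with $y=[\xi,\eta]\neq0$. We claim that $\ad y$ is nilpotent.

The operator $\xi\eta_1\xi\cdots\eta_j\xi$, with variable $\eta_i$, is a tensor with $j+2$ legs. It is the value on $\xi^{\otimes(j+1)}$ of a morphism of $\C$. Pairing one leg with $\eta$ gives a compatible tensor $F$. To see this, leave that leg free, tensor with elements of $I$, apply a shortening morphism to all the other legs, and pair the outputs with arbitrary sections. The result is an element $v\in L$, obtained from a morphism which does not increase the number of legs. So $I+Kv$ is extreme. Thus $v\in I$ and $\kappa(v,\eta)=0$, as required.

It follows that $\xi y^j=\xi(\eta\xi)^j=0$ for $j>m$. Since $y=\xi\eta+\eta\xi$ commutes with $\xi$, we get $y^{2j+1}=y^j\xi\eta y^j=0$. This proves the claim.

We now use Kostrikin's descent. Let $j\geq2$ be maximal with $y^jL_0\neq0$, and let $a\in L_0$. Up to a non-zero constant,
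\begin{equation}\label{eq-desc}
(\ad(y^ja))^n\text{ is the coefficient of }\sigma^{jn}\text{ in }\exp(\sigma y)\,a^n\exp(-\sigma y).
\end{equation}
So $y^ja$ is nilpotent on $\g_R$, and its cube kills $L_0$.

Consider all non-zero $y\in L_0$ which are nilpotent on $\g_R$ and satisfy $y^3L_0=0$. For each of them, $y^2L_0\neq0$ by Lemma~\ref{lm-nd}. Let $l$ be maximal with $y^l\neq0$ on $\g_R$. If $l=2$, then $y^2a$ is extreme for $a\in L_0$. Indeed, a morphism $\phi\colon\g^{\otimes n}\to\g^{\otimes n'}$ sends $(y^2a)^{\otimes n}$ to a multiple of the coefficient of $\sigma^{2n}$ in $\exp(\sigma y)\phi(a^{\otimes n})$, which has degree at most $2n'$. This is excluded. So $l\geq3$, and $y^l$ has finite rank by Lemma~\ref{lm-rank}.

Choose $y$ with $l$ minimal, and then with the rank of $y^l$ minimal. For $e=y^2a$, formula~\eqref{eq-desc} shows that $e^{l+1}=0$, that $e^l$ is a multiple of $y^la^ly^l$, and that $e^2L_0\subset y^2L_0$. By minimality, $e=0$ whenever the homogeneous polynomial $\det(y^la^l\mid y^lL)$ in $a$ vanishes. This polynomial has a non-trivial zero on every plane, so $y^2L_0$ is a line $Ke$. Then $e^2L_0=Ke$, which proves Proposition~\ref{pr-ext}.\qed

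\section{Proof of Theorem~\ref{th-conn}}

The argument has two stages. We first identify the Lie algebra over $R$, and then the objects on which it acts.

\subsection{The Lie algebra}
We keep the assumptions of the previous section.

\begin{proposition}\label{pr-lie}
We have $\g_R\simeq\mathfrak{sl}(W)$ or $\g_R\simeq\mathfrak{so}(W)$ for a module $W$ of infinite rank, which in the second case carries a perfect symmetric form.
\end{proposition}

\begin{proof}
We use the following results, over an algebraically closed field of characteristic zero. Suppose that a Lie algebra has no non-zero element $x$ with $(\ad x)^2=0$, and contains $e\neq0$ such that $(\ad e)^2$ has image $Ke$. Then the ideal generated by $e$ is simple and finitary~\cite{DFGG}. An infinite-dimensional simple finitary Lie algebra is a finitary special linear, orthogonal or symplectic algebra~\cite{Ba}.

These results apply to $L_0$, and the ideal is infinite-dimensional by Lemma~\ref{lm-nd}. So $e$ lies in a naturally embedded subalgebra $\s=\mathfrak{sl}_n$, $\mathfrak{so}_{2n}$ or $\mathfrak{sp}_{2n}$, with $n$ as large as we please. Let $V$ be its standard representation. Then $L_0$ is the sum of $\s$, of copies of $V$ and $V^*$, and of the centralizer of $\s$. Since $e$ is nilpotent on $\g_R$, the algebra $U(\s)$ acts through a finite-dimensional quotient. So $\g_R$ is a finite sum of isotypic components.

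We claim that the only non-trivial types in $L_1$ are $V$ and $V^*$. Let $\xi\in L_1$ be a highest weight vector of weight $\mu\neq0$. If $2\mu$ is a weight of $L_0$, then $\mu$ is a weight of $V$ or $V^*$. Otherwise $[\xi,\xi]=0$. Choose $\xi'\in L_1$ of weight $-\mu$ with $\kappa(\xi,\xi')=1$. Then $h=[\xi,\xi']$ kills $\xi$, and it is the sum of the Cartan element dual to $\mu$ and of an element centralizing $\s$.

So $h$ acts by $(\mu,\nu)-(\mu,\mu)\neq0$ on the vector of weight $\nu$ in $U(\s)\xi$, for each Weyl conjugate $\nu\neq\mu$. Hence $\nu+\mu$ or $\nu-\mu$ is a weight of $L_0$. The Weyl orbit of $\mu$ therefore has $O(n^2)$ elements. For large $n$, this forces $\mu$ to be conjugate to some $a\epsilon_1+b\epsilon_2$. Taking $\nu=a\epsilon_3+b\epsilon_4$ proves the claim.

Suppose that $\s=\mathfrak{sl}_n$. Then
\[
\g_R=\s_R\oplus\z\oplus(V\otimes U^*)\oplus(U\otimes V^*),
\]
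where the centralizer $\z$ acts on the module $U$ through a map $\rho$. If $z$ is a section of $\ker\rho$, then $\ad z\ad e=0$. So $\Omega$ kills the symmetric product of $z$ and $e$, and $z=0$ by Proposition~\ref{pr-inv}.

Normalize the pairing of $U$ with $U^*$ so that
\[
[v\otimes\phi,u\otimes v^*]=\phi(u)(v\otimes v^*)_0-v^*(v)\,z(u,\phi),
\]
where the index $0$ denotes the traceless part. The Jacobi identity with a second element of $U\otimes V^*$ gives $\rho z(u,\phi)=u\otimes\phi+\frac1n\phi(u)$. Put $W=V_R\oplus U$ and $t=\dim W$. The restriction of $\kappa$ to $\s$ is $2t$ times the trace form, so $t\neq0$. Hence $\rho z$ is invertible, and $\rho\colon\z\to\mathfrak{gl}(U)$ is an isomorphism. The brackets are now those of $\mathfrak{gl}(W)/R\simeq\mathfrak{sl}(W)$.

If $\s$ is orthogonal or symplectic, then $\g_R=\s_R\oplus\z\oplus(V\otimes U)$, where $U$ has a perfect form of the same type as $V$. The bracket on $V\otimes U$ has a component $(v,v')z(u,u')$ in $\z$. The Jacobi identity shows that $\rho z(u,u')$ is the standard generator of $\mathfrak{so}(U)$ or $\mathfrak{sp}(U)$. As before, $\rho$ is an isomorphism onto this algebra. So $\g_R$ is $\mathfrak{so}(V_R\oplus U)$ or $\mathfrak{sp}(V_R\oplus U)$, and the latter is $\mathfrak{so}((V_R\oplus U)\otimes\bar\one)$.
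\end{proof}

\subsection{The objects}
Let now $\C$ be connected, with natural Lie algebra $\mathfrak G$. A \emph{$\mathfrak G$-module} is a module with an action of $\mathfrak G_R$. Connectedness gives
\begin{equation}\label{eq-ff}
\Hom_{\mathfrak G}(Y_R,Y'_R)=\Hom(Y,Y')\otimes K
\end{equation}
for all objects $Y,Y'$ of $\C$.

Every subobject of $\mathfrak G$ is an ideal, so $\mathfrak G$ is a direct sum of commuting ideals which are simple objects. The abelian ones are copies of $\one$, and act on simple objects by scalars. The others satisfy the assumptions of Section~\ref{sec-cas}.

Let $\g_0$ be the sum of the ideals of moderate growth. By Deligne's theorem, each non-abelian one is an ideal in the Lie algebra of a linearly reductive supergroup. It is therefore a simple Lie algebra or $\mathfrak{osp}(1|2n)$~\cite{We}, and all its finite-dimensional representations are semisimple. The image of $U(\g_0)$ in $Y\otimes Y^*$ has moderate growth. So $\omega(\g_0)$ acts on each $Y_R$ through a finite-dimensional semisimple superalgebra. The representations which arise, together with the odd line, generate a category $\Rep(G)$ as in the theorem.

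Let $\g_1,\ldots,\g_r$ be the remaining ideals, and $W_j$ the modules given by Proposition~\ref{pr-lie}. Put $t_j=\dim W_j$. This lies in $k$, since it is algebraic over $\dim\g_j$. Let $\D_j$ be the corresponding category $\Del(GL_{t_j})$ or $\Del(O_{t_j})$ over $K$.

\begin{lemma}\label{lm-fft}
We have $t_j\notin\Z$. The functor from $\D=\Rep(G)\boxtimes\D_1\boxtimes\cdots\boxtimes\D_r$ to $\mathfrak G$-modules is fully faithful.
\end{lemma}

\begin{proof}
By Lemma~\ref{lm-rank}, any finite set of sections of $W_j$ and $W_j^*$ is contained in a non-degenerate pair of free summands, of arbitrarily large even rank. We restrict invariant tensors to these summands and apply the first fundamental theorem for general linear or orthosymplectic superalgebras~\cite{BR,LZ}. This shows that the matchings form a basis of the invariants in mixed tensor powers of $W_j$. So the functor is fully faithful on $\D_j$.

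By~\eqref{eq-ff}, the subcategory of $\D_j$ generated by the adjoint object is semisimple. If $t_j$ were an integer, it would map to the representations of a finite-dimensional Lie superalgebra. This functor would kill a non-zero Schur functor of the adjoint object, whereas a tensor functor from a semisimple tensor category is faithful. So $t_j\notin\Z$, and $\D_j$ is semisimple~\cite{D07}.

Finally, a non-trivial simple object of one factor has no invariants after tensoring with a module on which that factor's Lie algebra acts trivially. This gives full faithfulness on $\D$.
\end{proof}

\begin{lemma}\label{lm-obj}
Let $Y$ be a simple object of $\C$. For some tensor product $T$ of copies of the $W_j$ and $W_j^*$, the $\mathfrak G$-module $T\otimes Y_R$ has a non-zero summand on which $\g_1,\ldots,\g_r$ act trivially.
\end{lemma}

\begin{proof}
We treat the ideals one after the other, and drop the index $j$. All the $\mathfrak G$-modules $T\otimes Y_R$ have finite-dimensional endomorphism algebras. This follows from~\eqref{eq-ff}, because $W\otimes W^*$ is a summand of $R\oplus\g_R\oplus\g_R^{\otimes2}$.

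The image of $U(\g)$ in $Y\otimes Y^*$ is a quotient of $\bigoplus_{l\leq m}\g^{\otimes l}$ for some $m$. Write $W=V_R\oplus U$, where $V$ is even, non-degenerate in the orthogonal case, and of even dimension much larger than $m$. Let $\s$ be $\mathfrak{sl}(V)$ or $\mathfrak{so}(V)$. The weights of $\s$ on this image have $\ell^1$-norm at most $2m$. So root vectors are nilpotent on $Y_R$, and any two Weyl conjugate weights of $Y_R$ differ by a vector of norm at most $2m$. Hence each weight $\lambda$ of $Y_R$ has integer coordinates and norm $|\lambda|\leq2m$, after subtracting a constant in the linear case.

In the linear case, let the projector onto $V$ act on the weight space of $\lambda$ by $\sum\lambda_i$. This extends the action to $\mathfrak{gl}(W)$, and the identity acts by a scalar by~\eqref{eq-ff}. We use $\mathfrak{gl}(W)$ in place of $\g_R$ from now on.

Let $Y'$ be an indecomposable summand of some $T\otimes Y_R$, and let $d$ be the largest norm of its weights. We assume $0<d\leq2m$, and we find a summand of $W\otimes Y'$ or $W^*\otimes Y'$ with smaller $d$. This suffices, since $d=0$ means that $\g$ acts trivially.

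Take a highest weight vector $y$ for $\s$, of weight $\lambda$ with $|\lambda|=d$. Thus $\lambda$ is a partition or a pair of partitions with $d$ boxes. The root spaces between $V$ and $U$ which increase the norm kill $y$. At a zero coordinate of $\lambda$ this applies in both directions, so $\mathfrak{gl}(U)$ or $\mathfrak{so}(U)$ kills $y$ as well. By the Poincar\'e--Birkhoff--Witt theorem, each invariant of $U(\g_R)$ therefore acts on $y$ by the same scalar as on the simple object $T_\lambda$ of $\D_j$. In particular, in its usual normalization, the Casimir operator $C$ has on $Y'$ the single eigenvalue
\[
c(\lambda)=|\lambda|\tau+2\operatorname{cont}(\lambda).
\]
Here $\operatorname{cont}$ is the sum of the contents of the boxes, and $\tau$ is $t$ in the linear case and $t-1$ in the orthogonal case.

Let $\mu$ be obtained by removing a box from $\lambda$. Choose $W'\in\{W,W^*\}$ such that $T_\mu\subset W'\otimes T_\lambda$. Since $\tau\notin\Z$, the summands $T_\nu$ of this product have distinct values $c(\nu)$. For a polynomial $f$, the partial trace of $f(C)$ over $W'$ is an invariant of $U(\g_R)$. So it acts on $y$ by
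\[
\sum_\nu f(c(\nu))\frac{\dim T_\nu}{\dim T_\lambda}.
\]
These dimensions are non-zero. Hence $c(\mu)$ is the eigenvalue of $C$ on some indecomposable summand of $W'\otimes Y'$. Let $d'\leq d+1$ be the largest norm of a weight of this summand. The formula for the eigenvalue gives $(d'-d+1)\tau\in2\Z$. This excludes $d'=d$ and $d'=d+1$.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{th-conn}]
Let $Y$ be simple. Decompose the summand given by Lemma~\ref{lm-obj} under $\g_0$, and tensor with a suitable object of $\Rep(G)$. We find an object $T$ of $\D$ such that $T^*\otimes Y_R$ has the trivial $\mathfrak G$-module $R$ as a summand. This gives maps $T\to Y_R\to T$ whose composite has non-zero trace. The composite in the other order is then a non-zero scalar, by~\eqref{eq-ff}. So $Y_R$ is a summand of $T$, and it comes from $\D$ by Lemma~\ref{lm-fft}. Both $\C\otimes K$ and $\D$ are full tensor subcategories of the category of $\mathfrak G$-modules, and we have shown that the first is contained in the second.
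\end{proof}

\section{What remains open}

We do not prove that spectral measures exist in every semisimple tensor category. Outside the connected case, our only general constraint on them is Theorem~\ref{th-free}. It is natural to ask whether a semisimple category with zero Lie algebra is always discrete in the sense of~\cite{HS}, and whether Corollary~\ref{cor-gauss} has an analogue for discrete categories.

We also make no progress on the two conjectures on pseudopolynomials in~\cite[\S\,5]{FFK}. Our results only restrict the shape that a categorical explanation of them could take. If the relevant category is connected, its laws must be those of Corollary~\ref{cor-gauss}. If it has no non-trivial object of moderate growth, their cumulants must be non-negative integers.

\end{document}
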